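\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\SP}{\mathbb{S}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Fixed angle scattering without compact support]{Fixed angle scattering: global uniqueness for potentials without compact support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scattering amplitudes for two opposite incident directions determine potentials which are neither small nor compactly supported. In dimension three this holds in the class of real potentials with $|q(x)|\le C(1+|x|)^{-\rho}$, $\rho>2$, having no bound states and no zero energy resonance. No smoothness is required. For rapidly decaying potentials bound states are allowed and, in contrast with dimension one, no information about them is needed. In particular, in every dimension $n\ge3$, a real Schwartz potential for which zero is neither an eigenvalue nor a resonance is determined among all real Schwartz potentials.
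\end{abstract}

\maketitle

\section{Introduction and main results}

Inverse scattering theory for the operator $H=-\Delta+q$ in $\RR^n$ asks whether $q$ can be identified from the scattering amplitude $u_\infty(k,\theta,\theta')$, the far field in the direction $\theta'$ produced by the plane wave $e^{ik\theta\cdot x}$. When the whole amplitude is known, its high energy limit gives the Fourier transform of $q$. This uses a function of $2n-1$ variables to find a function of $n$. In the fixed angle problem only one incident direction $\theta$ and its opposite are kept, so that the data also depend on $n$ variables.

The early results on this problem gave uniqueness for small or generic compactly supported potentials \cite{St,BCL} (see \cite{BCL} also for the work of Prosser on small potentials), and the identification of the zero potential \cite{BLM}. For large potentials, Ruiz \cite{Ru} and Mero\~no \cite{Me} recovered the main singularities from the Born approximation, and uniqueness is stated as an open question in \cite{Me}. Rakesh and Salo \cite{RS1,RS2} then proved uniqueness for real $q\in C_c^\infty(\RR^n)$, $n\ge2$. See \cite{MPS} for first order perturbations, and \cite{HZZZ} for the recovery of the convex support of a bounded potential.

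All these global results assume compact support, and the assumption is at the base of the method of \cite{RS2}. It converts far field data into Cauchy data for the wave equation on a bounded cylinder, where Carleman estimates with arbitrarily strong weights can be used. On the other hand, the potentials of quantum scattering theory usually just decay at infinity, and for them uniqueness is known to fail in related problems. There are Schwartz potentials in the plane which are transparent at a fixed energy \cite{GN}. On the line, a Schwartz potential with a bound state can be deformed without changing its scattering matrix at any energy \cite{DT}.

In this work we remove the assumption of compact support. Let $\jp x=(1+|x|^2)^{1/2}$ and let $L^2_\sigma$ be the space with norm $\norm g_\sigma=\norm{\jp x^\sigma g}_{L^2}$. We write $H^2_\sigma$ for the corresponding Sobolev space, and we say that $g$ \emph{decays rapidly} if $g\in L^2_\sigma$ for all $\sigma$. If $n=3$, let $\mathcal Q$ be the class of real measurable functions such that
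\begin{equation}\label{eq.decay}
|q(x)|\le C\jp x^{-\rho}\quad\text{for some }\rho>2.
\end{equation}
If $n\ge4$, let $\mathcal Q$ be the class of real Schwartz functions. We call $q\in\mathcal Q$ \emph{regular} if zero is neither an eigenvalue nor a resonance, that is, if $H\psi=0$ has no nonzero bounded solution tending to zero at infinity. Two potentials have \emph{the same fixed angle data} if, for one fixed $\theta\in\SP^{n-1}$ and both signs,
\begin{equation}\label{eq.data}
u_{\infty,1}(k,\pm\theta,\cdot)=u_{\infty,2}(k,\pm\theta,\cdot)\quad\text{in }L^2(\SP^{n-1}),\text{ for all }k>0.
\end{equation}

\begin{theorem}\label{teo.1}
Let $n=3$ and let $q_1,q_2$ be real potentials satisfying \eqref{eq.decay}. Assume that both are regular and have no negative eigenvalues. If they have the same fixed angle data, then $q_1=q_2$.
\end{theorem}

The spectral hypotheses hold for all nonnegative potentials. Condition \eqref{eq.decay} is the rate of decay in Ikebe's construction of the scattering solutions \cite{Ik}. Theorem \ref{teo.1} is a three dimensional counterpart of the classical theorem that on the line the reflection coefficient determines a decaying potential without bound states (see \cite{DT}). When there are bound states, one dimensional data must be supplemented with norming constants. The next result shows that for rapidly decaying potentials this is unnecessary in higher dimensions.

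\begin{theorem}\label{teo.2}
Let $n\ge3$ and $q_1,q_2\in\mathcal Q$. Assume that $q_2$ is regular and that $q_1-q_2$ decays rapidly. If they have the same fixed angle data, then $q_1=q_2$.
\end{theorem}

Here nothing is assumed about the spectrum of $q_1$ or the negative spectrum of $q_2$. In both theorems one incident direction is enough if the potentials are even, since then the data for $\theta$ give those for $-\theta$. To our knowledge these are the first uniqueness results for the fixed angle problem that need neither compact support nor smallness.

We do not treat a single direction in general, the case $n=2$, or slowly decaying differences in the presence of bound states. Nor do we treat pairs in which neither potential is regular, so that the theorem of \cite{RS2} is not entirely contained in ours.

The proofs start from a formula expressing $q_2-q_1$ in terms of the trace of a wave on a characteristic hyperplane, plus a sum over the bound states. Formulas of this kind go back to Newton \cite{Ne} and Morawetz \cite{Mo}. The idea of joining the two waves across that hyperplane and applying a Carleman estimate is due to Rakesh and Salo, who adapted the method of \cite{BK,IY}. We turn it into an argument of unique continuation from infinity, which needs three new ingredients.

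The first is a trace estimate with time independent weights of polynomial growth, uniform in the order of growth (Proposition \ref{prop.main}). The second deals with the shadow cast by the potential, where the scattered wave has a decay which is critical for that estimate. We gain decay from the fact that the critical part of the wave is short in time. The third is the control of the bound state terms. Their decay is at first known only in the incident direction, and we spread it over the sphere with a Carleman estimate in parabolic coordinates. This step uses that $\SP^{n-1}$ is connected.

Section \ref{sec.2} sets up the problem and reduces Theorem \ref{teo.1} to Theorem \ref{teo.2} and a decay statement. The trace estimate is proved in section \ref{sec.3} and the decay statement in section \ref{sec.4}. Section \ref{sec.5} treats the bound states and ends the proof of Theorem \ref{teo.2}. The facts we need about the direct problem are proved in the appendix.

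\section{The fixed angle scattering problem for decaying potentials}\label{sec.2}

We fix $\rho\in(2,5/2)$ for which the potentials satisfy \eqref{eq.decay}, and $\sigma_0\in(1,\rho/2)$. We take $\theta=e_n$ and write $z=x\cdot\theta$ and $r=|x|$.

Let $R_0(k)=(-\Delta-k^2)^{-1}$ for $\Im k>0$. For real $k\neq0$ its boundary value maps $L^2_\sigma$ to $L^2_{-\sigma}$ if $\sigma>1/2$. Moreover $1+R_0(k)q$ is invertible on $L^2_{-\sigma_0}$, by \cite{Ag} and the absence of positive eigenvalues \cite{Ka}. Hence there is a unique solution of the Lippmann-Schwinger equation
\[
u=e^{ik\theta\cdot x}+u_s(k,\theta,x),\qquad u_s=-R_0(k)(qu),\qquad u_s\in L^2_{-\sigma_0}.
\]
We have $qu\in L^2_\sigma$ for some $\sigma>1/2$, so the trace theorem defines
\[
u_\infty(k,\theta,\theta')=\int_{\RR^n}e^{-ik\theta'\cdot y}q(y)u(y)\,dy
\]
as an $L^2$ function of $\theta'$. Changing the sign of $k$ conjugates $u$. Thus \eqref{eq.data} also holds for $k<0$.

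We use functions $w(s,x)$, where $s=t-z$ is the time elapsed since the passage of the incident front. We put $\widehat w(k,x)=\int e^{iks}w(s,x)\,ds$ and
\[
[w](x)=\norm{w(\cdot,x)}_{L^2(\RR)},\qquad X_\sigma=\{w:[w]\in L^2_\sigma\}.
\]
A function of $k$ applied to $w$ always acts as a Fourier multiplier. In these coordinates the spatial gradient and the wave operator are
\[
D=\nabla-\theta\partial_s,\qquad P=\partial_s^2-D\cdot D=2\partial_s\partial_z-\Delta,
\]
and $D_r=(x/r)\cdot D$. Under the map $w\mapsto y=e^{ikz}\widehat w(k,\cdot)$, the operators $D$, $P$ and $\partial_z$ become $\nabla$, $-\Delta-k^2$ and $\partial_z-ik$. If $w,Pw\in X_{-N}$ for some $N$, then $\partial_zw\in H^1(\RR;H^{-2}_{loc})$, so $\partial_zw(s)$ is defined for every $s$.

The two scattered waves are given by
\[
\widehat v^{\,+}(k,x)=e^{-ikz}u_s(k,\theta,x),\qquad \widehat v^{\,-}(k,x)=e^{-ikz}u_s(-k,-\theta,x).
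\]
Both solve $(-\Delta-2ik\partial_z+q)\widehat v=-q$. The next two propositions are proved in the appendix.

\begin{proposition}\label{prop.size}
If $q\in\mathcal Q$ is regular, there is a $\delta>0$ such that
\[
[v^\pm]\le C\jp x^{-1/2},\qquad [1_{|k|\le2}\,v^\pm]\le C\jp x^{-1/2-\delta}.
\]
If $n=3$, each of $v^\pm$ is moreover a sum $v^\flat+v^\sharp$, where $v^\flat$ is supported in $|s|\le1$ and $[v^\sharp]\le C\jp x^{-1/2-\delta}$.
\end{proposition}

Since $q\in L^{n/2}$, the operator $H$ has finitely many negative eigenvalues. We denote them by $-\kappa^2$, $\kappa>0$.

\begin{proposition}\label{prop.formula}
Let $q\in\mathcal Q$ and assume that $v^\pm\in X_{-N}$ for some $N$. Then there are $\psi_\kappa^\pm\in\ker(H+\kappa^2)$ such that
\begin{equation}\label{eq.past}
v^\pm(s,x)=\sum_\kappa e^{\pm\kappa(s+z)}\psi^\pm_\kappa(x)\quad\text{for }\pm s<0,
\end{equation}
and
\begin{equation}\label{eq.formula}
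2\partial_z(v^+-v^-)(0)=-q+2\sum_\kappa\partial_z\big(e^{\kappa z}\psi_\kappa^+-e^{-\kappa z}\psi_\kappa^-\big).
\end{equation}
\end{proposition}

The data enter through the following result of Agmon \cite[Theorem 3.2]{Ag}. Let $k\ne0$ be real, $\sigma>1/2$, and let $g\in L^2_\sigma$ have a Fourier transform which vanishes on the sphere of radius $|k|$. Then
\begin{equation}\label{eq.agmon}
R_0(k)g=R_0(-k)g\in H^2_{\sigma-1}.
\end{equation}
We call $w$ \emph{nonradiating} if for almost every $k$ the function $e^{ikz}\widehat w(k)$ has this form, for some $\sigma>1/2$.

From now on $q_1,q_2\in\mathcal Q$ satisfy \eqref{eq.data}, and we put
\[
f=q_2-q_1,\qquad w^\pm=v_1^\pm-v_2^\pm,\qquad w=w^+-w^-,\qquad V=v_2^+-v_2^-.
\]
Since $u_1-u_2=R_0(k)(q_2u_2-q_1u_1)$, the functions $w^\pm$ and $w$ are nonradiating. They satisfy
\begin{equation}\label{eq.wpm}
(-\Delta-2ik\partial_z)\widehat w^{\,\pm}=f(1+\widehat v_2^{\,\pm})-q_1\widehat w^{\,\pm}.
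\end{equation}
If Proposition \ref{prop.formula} applies to both potentials, we obtain the closed system
\begin{equation}\label{eq.system}
Pw=fV-q_1w,\qquad f=2\partial_zw(0)-2\sum_\kappa\partial_z(Y_\kappa^+-Y_\kappa^-),
\end{equation}
where $Y^\pm_\kappa=e^{\pm\kappa z}(\psi^\pm_{1,\kappa}-\psi^\pm_{2,\kappa})$. Here $-\kappa^2$ runs over the eigenvalues of both operators, and $\psi^\pm_{j,\kappa}=0$ if it is not an eigenvalue of $-\Delta+q_j$.

\begin{proposition}\label{prop.decay}
Under the hypotheses of Theorem \ref{teo.1}, $f$ decays rapidly.
\end{proposition}

This is proved in section \ref{sec.4}.

\begin{proof}[Proof of Theorem \ref{teo.1}]
By Proposition \ref{prop.decay}, the hypotheses of Theorem \ref{teo.2} are satisfied.
\end{proof}

\section{Estimates on the characteristic hyperplane}\label{sec.3}

In this section $w$ denotes a general function of $(s,x)$. A dot stands for the derivative $r\partial_r$. To a positive smooth function $T$ on $(0,\infty)$ we associate
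\begin{equation}\label{eq.mu}
h(r)=\int_1^rT(r')\,\frac{dr'}{r'},\qquad \mu^2=\frac{re^{2h}}{T}.
\end{equation}
Fix $0<\eps\le1/2$, and let
\[
\beta=\frac r{1+r},\qquad\beta_\eps=\beta(1+r)^{-\eps}.
\]
We say that $T$ is \emph{admissible}, with constant $c_0>0$, if it is bounded and
\[
T\ge1,\qquad c_0T\beta_\eps\le\dot T\le T,\qquad|\ddot T|\le\dot T.
\]
If $0\le a\le1\le b$, adding $ar/(b+r)$ to $T$ preserves admissibility, with constant $c_0/2$, and multiplies $\mu^2$ by a factor comparable to $(1+r/b)^{2a}$.

\begin{proposition}\label{prop.main}
Let $T$ be admissible and let $w,Pw\in X_N$ for all $N$. Then
\begin{multline}\label{eq.main}
\int\mu^2\Big(T^{1/4}\beta\,|\partial_zw(0)|^2+\frac{T^3\beta_\eps}{r^3}[w]^2\Big)dx\\
\le C\int r\mu^2\Big([Pw]^2+(1+r)^\eps[1_{|k|\le1}Pw]^2\Big)dx,
\end{multline}
where $C$ depends only on $n$, $\eps$ and $c_0$.
\end{proposition}

We begin with an estimate at fixed frequency. It is a version of the radial energy method of \cite{Ka,CV,Da}; see \cite{KT} for weights convex in $\log r$.

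\begin{lemma}\label{lem.carleman}
Let $k^2\in\RR$, $\inf T>0$, and assume that $Q:=T\dot T-\frac12\ddot T+k^2r^2\ge0$. If $y\in H^2_{loc}$, $g=(\Delta+k^2)y$ and $e^h(|y|+|\nabla y|+r|g|)\in L^2$, then
\[
\int\frac{\mu^2}r\Big(T^2\Big|\partial_ry+\frac{T+n/2-1}ry\Big|^2+\frac{TQ}{r^2}|y|^2\Big)dx\le\frac14\int r\mu^2|g|^2dx.
\]
\end{lemma}

\begin{proof}
We may take $y\in C_c^\infty(\RR^n\setminus\{0\})$. Indeed, the error on the right produced by a dilated cutoff at infinity tends to zero by hypothesis, and the same holds at the origin by Hardy's inequality. In the variable $t=\log r$, the function $U=r^{n/2-1}e^hy$ solves
\[
\ddot U-2T\dot U+\big(T^2-\dot T+k^2r^2+\Delta_{\SP^{n-1}}-(n/2-1)^2\big)U=r^{n/2+1}e^hg=:\tilde g.
\]
Pairing with $-\dot U$ in $L^2(\RR\times\SP^{n-1})$ and taking real parts gives
\[
\int2T|\dot U|^2+Q|U|^2\le\int|\tilde g||\dot U|\le\int T|\dot U|^2+\frac{|\tilde g|^2}{4T}.
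\]
This is the statement, written in the variables of the cylinder.
\end{proof}

Gradients will be estimated by testing the equation with $\zeta\bar y$. If $\zeta\geq0$ and $|\nabla\zeta|\le b\zeta$ for a positive function $b$, this gives
\begin{equation}\label{eq.cacc}
\int\zeta|\nabla y|^2\le C\int\zeta\big((b^2+|k|^2)|y|^2+b^{-2}|(\Delta+k^2)y|^2\big).
\end{equation}

\begin{lemma}\label{lem.finite}
Let $w$ be nonradiating and $Pw\in X_\sigma$ with $\sigma>1$. Then $w\in X_{\sigma'-2}$ and $Dw,\partial_zw\in X_{\sigma'-1}$ for every $\sigma'<\sigma$. If $\widehat w$ vanishes for $|k|<1$, then $w,Dw,\partial_zw\in X_{\sigma-1}$.
\end{lemma}

\begin{proof}
By \eqref{eq.agmon}, $y=e^{ikz}\widehat w(k)\in H^2_{\sigma-1}$ for almost every $k$. Take
\[
T=(\sigma-1)\Big(1-\frac1{2(1+r^a)}\Big),\qquad0<a\le\frac{\sigma-1}2.
\]
Then $|\ddot T|\le T\dot T$, and for $r\ge1$ we have $\dot T\sim r^{-a}$ and $e^h\sim r^{\sigma-1}$. Apply Lemma \ref{lem.carleman}, and apply it again with the origin moved to $3\theta$ in order to cover the unit ball. We get
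\[
\norm y_{\sigma-2-a/2}+|k|\norm y_{\sigma-1}\le C\norm{(\Delta+k^2)y}_\sigma
\]
uniformly in $k$. Now use \eqref{eq.cacc} with $\zeta$ a power of $\jp x$ and $b=C/\jp x$, and integrate in $k$.
\end{proof}

The next lemma passes from integrals in $s$ to traces. Its point is that the first factor on the right contains the conjugated radial derivative, which Lemma \ref{lem.carleman} controls best, and not the full gradient.

\begin{lemma}\label{lem.trace}
Let $T\ge1$ be bounded. Let $\nu(r)>0$ be smooth for $r>0$, with $\nu=O(r^2)$ at the origin and
\[
|r\partial_r\log\nu-T|\le A,\qquad|(r\partial_r)^2\log\nu|\le AT.
\]
If $w,Pw\in X_{-N}$ for some $N$, then, with $C=C(n,A)$,
\begin{multline*}
\sup_s\int\nu^2|\partial_zw(s)|^2dx\\
\le C\int\nu^2\Big([Pw]+\frac Tr\Big[D_rw+\frac Trw\Big]+\frac T{r^2}[w]\Big)\Big([\partial_zw]+\frac Tr[w]\Big)dx.
\end{multline*}
\end{lemma}

\begin{proof}
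Assume that the right side is finite. Restricting $\widehat w$ to $|k|\le K$ decreases every bracket, and the traces converge in $H^{-2}_{loc}$ as $K\to\infty$. So we may assume that $\widehat w$ has bounded support in $k$. Then $w\in H^1(\RR;H^2_{-N})$ by ellipticity. Put $W=\nu w$, $\gamma=\nabla\log\nu$, and
\[
\mathcal A=\nu\Big(|Pw|+\frac Tr\Big|D_rw+\frac Trw\Big|+\frac T{r^2}|w|\Big),\qquad\mathcal B=\nu\Big(|\partial_zw|+\frac Tr|w|\Big).
\]
We have $|\gamma|\le CT/r$, $|\nabla\gamma|\le CT/r^2$, $|\gamma\cdot DW|\le C\mathcal A$ and $|\partial_zW|+|\gamma W|\le C\mathcal B$. Also
\[
(P-|\gamma|^2)W=\nu Pw-2\gamma\cdot DW-(\operatorname{div}\gamma)W=O(\mathcal A).
\]
Write $\gamma_z=\gamma\cdot\theta$. Integration by parts in $x$ gives
\begin{align*}
\frac d{ds}\int|\partial_zW|^2&=\Re\int(P-|\gamma|^2)W\,\partial_z\overline W-\frac12\int\partial_z(|\gamma|^2)|W|^2,\\
\frac d{ds}\int|\gamma_zW|^2&=-2\Re\int(\gamma\cdot DW)\,\gamma_z\overline W-\int\operatorname{div}(\gamma_z\gamma)|W|^2.
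\end{align*}
Both right sides are bounded in absolute value by $C\int\mathcal A\mathcal B\,dx$. Since $\nu\partial_zw=\partial_zW-\gamma_zW$, the lemma follows by integrating in $s$ and using the Cauchy-Schwarz inequality in that variable.

To justify the computation at infinity, perform it with $\nu\jp{x/R}^{-M}$ for a large $M$. The additional terms are bounded by $C_M\iint r^2(R^2+r^2)^{-1}\mathcal A\mathcal B$, which tends to zero as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.main}]
For admissible $T$ and real $k$ we have $Q\ge\frac12T\dot T+k^2r^2$. So the bound for $[w]$ follows directly from Lemma \ref{lem.carleman}.

To bound the trace, let $\Theta(r)>0$ be $O(r)$ at the origin, with the first two $r\partial_r$ derivatives of $\log\Theta$ bounded. Suppose that
\begin{equation}\label{eq.Theta}
\Theta\le C\,\frac{T^2\dot T+Tk^2r^2}{T^2+k^2r^2}
\end{equation}
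for all $k$ in the support of $\widehat w$. In particular $\Theta\le CT$. Let $J=\int r\mu^2[Pw]^2$. Lemma \ref{lem.carleman} and \eqref{eq.cacc}, with $\zeta=\Theta\mu^2/r$ and $b=CT/r$, give
\[
\int\frac{\mu^2}r\Big(T^2\Big[D_rw+\frac{T+n/2-1}rw\Big]^2+\Theta\Big([\partial_zw]+\frac Tr[w]\Big)^2\Big)dx\le CJ.
\]
Apply Lemma \ref{lem.trace} with $\nu^2=\mu^2\Theta(1+\Theta)^{-1/2}$. In its first factor we may replace $D_r+T/r$ by $D_r+(T+n/2-1)/r$, at the cost of a multiple of the term $Tr^{-2}[w]$. For this term we use $\nu^2\le\mu^2\Theta$, and for the other two we use $\nu^2\le\mu^2\Theta^{1/2}$ and the Cauchy-Schwarz inequality. The result is
\begin{equation}\label{eq.traceTheta}
\int\mu^2\Theta(1+\Theta)^{-1/2}|\partial_zw(0)|^2dx\le CJ.
\end{equation}

The quotient in \eqref{eq.Theta} is always at least $\dot T\ge c_0T\beta_\eps$, and it is at least $T/2$ if $|k|r\ge T$. Separating the cases $r\le T$ and $r\geq T$, we see that $\Theta=T^{1/2}\beta$ is allowed when $|k|\ge1$. This proves the required bound for $1_{|k|>1}w$.

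For $1_{|k|\le1}w$ we use \eqref{eq.traceTheta} with $\Theta=T\beta_\eps$ and with the weight associated to $T+\eps\beta/2$. The square of this weight is comparable to $(1+r)^\eps\mu^2$. Since $(1+r)^\eps\Theta(1+\Theta)^{-1/2}\ge\beta\sqrt{T/2}$, the proof is complete.
\end{proof}

\section{Rapid decay of the difference of the potentials}\label{sec.4}

If $f\in L^2_{\sigma-1/2}$, then $fV\in X_\sigma$, and the estimates of the previous section return $\partial_zw(0)\in L^2_{\sigma-1/2}$, with no gain. We obtain a gain from the splitting in Proposition \ref{prop.size}.

\begin{proof}[Proof of Proposition \ref{prop.decay}]
By Proposition \ref{prop.size} we have $v_j^\pm\in X_{-\sigma_0}$, so \eqref{eq.system} holds, with $f=2\partial_zw(0)$. Decrease $\delta$ so that $2\delta\le\rho-2$. The property
\begin{equation}\label{eq.induction}
f\in L^2_{\sigma-1/2}\quad\text{and}\quad Pw\in X_\sigma
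\end{equation}
holds for $\sigma=\sigma_0$. We show that if it holds for some $\sigma>1$, then it holds for $\sigma+\delta/4$.

By Lemma \ref{lem.finite}, $q_1w\in X_{\sigma+\delta}$. Since $f$ is bounded, it is therefore enough to prove that
\begin{equation}\label{eq.goal}
\int_{r\ge1}\jp x^{2\sigma-1+\delta/2}|\partial_zw(0)|^2dx<\infty.
\end{equation}
Let $\chi(k)$ be smooth, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Put $w_l=\chi w$ and $w_h=w-w_l$. Both are nonradiating, and Proposition \ref{prop.size} gives
\begin{equation}\label{eq.split}
Pw_l\in X_{\sigma+\delta},\qquad Pw\in\jp s^{-1}X_\sigma+X_{\sigma+\delta}.
\end{equation}
Lemma \ref{lem.trace} with $T=1$ and $\nu=\beta^2\jp x^{a/2}$ shows that, for $\tilde w=w_l$ or $w_h$,
\begin{multline}\label{eq.tracefinite}
\sup_s\int_{r\ge1}\jp x^{a}|\partial_z\tilde w(s)|^2dx\\
\le C\int\jp x^{a}\Big([P\tilde w]+\frac{[D\tilde w]}{\jp x}+\frac{[\tilde w]}{\jp x^2}\Big)\Big([\partial_z\tilde w]+\frac{[\tilde w]}{\jp x}\Big)dx.
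\end{multline}
Together with Lemma \ref{lem.finite}, this proves \eqref{eq.goal} for $w_l$.

Let $g=\partial_zw_h$. For $w_h$, Lemma \ref{lem.finite} shows that the first factor in \eqref{eq.tracefinite} and $[w_h]/\jp x$ are in $L^2_\sigma$, and that $g\in X_{\sigma-1}$. Hence it remains to prove that
\begin{equation}\label{eq.gain}
g\in X_{\sigma-1+\delta/2}.
\end{equation}
Taking $a=2\sigma-1$ in \eqref{eq.tracefinite}, we already know that
\begin{equation}\label{eq.gknown}
g\in X_{\sigma-1}\cap\jp sX_{\sigma-1/2}.
\end{equation}

Let $\xi$ be the variable dual to $x$ and put $\omega=\theta+\xi/k$. The symbols of $P$, $D$ and $\partial_z$ are $k^2(|\omega|^2-1)$, $ik\omega$ and $ik(\omega_3-1)$. If $m$ is a symbol of order zero, then $m(\omega)$ and $k^{-1}m(\omega)$ are bounded with all their derivatives in $(k,\xi)$ for $|k|\ge1/2$. The corresponding multipliers, cut off smoothly near $k=0$, therefore preserve all the spaces $\jp s^jX_{\sigma'}$.

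Choose $b\in C_c^\infty(\RR^3\setminus\{0\})$ equal to $1$ near the unit sphere. Then
\[
(1-b(\omega))g=\frac{i(\omega_3-1)(1-b(\omega))}{k(|\omega|^2-1)}(1-\chi)Pw\in X_\sigma.
\]
For the remaining part put $y=k^{-1}b(\omega)g$. Then $y$ and $Dy$ belong to the space in \eqref{eq.gknown}, while $Py=i(\omega_3-1)b(\omega)(1-\chi)Pw$ belongs to the second space in \eqref{eq.split}. Since $\delta\le1/2$, it follows that
\begin{equation}\label{eq.pairing}
\iint\jp x^{2\sigma-1+\delta}|Py|\,(|Dy|+|y|)\,dx\,ds<\infty.
\end{equation}
We use this in the Morawetz identity
\[
\iint\Phi''(Dy,\overline{Dy})=\frac14\iint(\Delta^2\Phi)|y|^2+\Re\iint Py\;\overline{\big(\nabla\Phi\cdot Dy+\tfrac12(\Delta\Phi)y\big)},
\]
with $\Phi(x)=A(\jp x^2)$ and $A(t)=t^{\sigma+\delta/2}(1+t/R)^{-\delta/2}$. For fixed $R$, $\Phi$ is a symbol of order $2\sigma$. The identity is then justified at each frequency by cutting off at infinity, because $y,Dy\in X_{\sigma-1}$ and $Py\in X_\sigma$.

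The function $E=tA'/A=\sigma+\frac\delta2(1+t/R)^{-1}$ satisfies $tE'\ge1-E$. Thus $t^2A''/A\ge(E-1)^2$, and consequently $\Phi''\ge2A'\ge2\Phi\jp x^{-2}$. By \eqref{eq.pairing} the right side of the identity is bounded uniformly in $R$. Letting $R\to\infty$ we get $Dy\in X_{\sigma-1+\delta/2}$. Finally $b(\omega)g=-i|\omega|^{-2}\omega\cdot Dy$, and $\omega\neq0$ on the support of $b$. This proves \eqref{eq.gain}.
\end{proof}

\section{Estimates of the bound state terms}\label{sec.5}

We now assume the hypotheses of Theorem \ref{teo.2}. Let $\delta$ be given by Proposition \ref{prop.size} for $q_2$, and fix $0<\eps\le\min(2\delta,\rho-2)$. We use two families of weights,
\begin{align}
T&=\tau+\tau r(1+r^\eps)^{-1/\eps},&&\tau\ge1,\tag{I}\\
T&=1+rp(r),\quad p(r)=\lambda\big(1+(r/\ell)^\eps\big)^{-1/\eps},&&\ell\ge1.\tag{II}
\end{align}
Here $\lambda>0$ is fixed so that $4\lambda\le\kappa$ for all the eigenvalues $-\kappa^2$ of both operators. The second family approximates $e^{\lambda r}$ by weights of polynomial growth, as in the work of Froese and Herbst \cite{FH}.

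If $d=(1+(r/\ell)^\eps)^{-1}$ and $L=rd^{1/\eps}$, then
\[
L\sim\frac r{1+r/\ell},\qquad\dot L=dL,\qquad\ddot L=\big(d-\eps(1-d)\big)\dot L.
\]
So both families are admissible, with a constant independent of $\tau$ and $\ell$. All the constants below are independent of these two parameters, except in the proof of the next lemma.

\begin{lemma}\label{lem.rapid}
We have $w^\pm\in X_N$ for all $N$. The system \eqref{eq.system} holds, and every $Y_\kappa^\pm$ decays rapidly.
\end{lemma}

\begin{proof}
By Proposition \ref{prop.size}, $fv_2^\pm\in X_N$ for all $N$. Iterating \eqref{eq.agmon} in \eqref{eq.wpm}, we find that $\widehat w^{\,\pm}(k)\in H^2_N$ for all $N$ and almost every $k$. Apply Lemma \ref{lem.carleman} with the family (I). Since $r^4|q_1|^2\le C\beta_\eps$, the term with $q_1$ is absorbed for large $\tau$, uniformly in $k$. Using two centers as before, for each $N$ we find an $N'$ such that
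\[
\norm{\widehat w^{\,\pm}(k)}_N\le C\jp k^{-1}\norm{f(1+\widehat v_2^{\,\pm}(k))}_{N'}.
\]
The right side is square integrable in $k$. In particular Proposition \ref{prop.formula} applies to $q_1$ as well. By \eqref{eq.past} and the linear independence of the exponentials, $|Y_\kappa^\pm|\le C[w^\pm]$.
\end{proof}

Let $\mathcal E=\beta|f|^2+\beta_\eps r^{-3}[w]^2$. By \eqref{eq.system}, Proposition \ref{prop.size} and the choice of $\eps$, the right side of \eqref{eq.main} is at most $C\int\mu^2\mathcal E$, which is finite. Therefore, for both families,
\begin{equation}\label{eq.closed}
\int T^{1/4}\mu^2\mathcal E\le C\int\mu^2\mathcal E+C\sum_{\kappa,\pm}\int T^{1/4}\beta\mu^2|\partial_zY_\kappa^\pm|^2.
\end{equation}
Without bound states, the family (I) gives $f=0$ at once. In general we must estimate the last sum.

By symmetry we consider only the sign $+$. Fix $\kappa$ and write $\psi_j=\psi_{j,\kappa}^+$, $\psi=\psi_1-\psi_2$ and $Y=e^{\kappa z}\psi$. Then
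\begin{equation}\label{eq.psi}
(\Delta-\kappa^2)\psi=q_1\psi-f\psi_2,\qquad|\psi_j|+|\nabla\psi_j|\le C\jp x^{-1}e^{-\kappa r}.
\end{equation}
The bound follows from the maximum principle and interior estimates, because $r^{-1}e^{-\kappa r}(1-r^{-1/2})$ is a supersolution of $-\Delta+\kappa^2-|q_j|$ for large $r$.

For $e\in\SP^{n-1}$ let $\alpha=\alpha_e=(r+x\cdot e)/2$. For the family (II) let
\[
M(r)=(1+r)^2(1+r/\ell)\exp\Big(2\int_0^rp\Big).
\]
This function is increasing, $\mu^2\le CM$ everywhere, and $\mu^2\sim M$ for $r\ge1$. The weight in the next lemma is modeled on those used in strong unique continuation for the heat equation \cite{Es}.

\begin{lemma}\label{lem.parabolic}
Assume that $e^{\kappa\alpha}\psi$ decays rapidly. Then, for the family (II) and large $\ell$,
\[
\int T(\alpha)^2M(\alpha)e^{2\kappa\alpha}|\psi|^2\,\frac{dx}r\le C+C\int\beta\mu^2|f|^2dx.
\]
\end{lemma}

\begin{proof}
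Take $e$ as the last axis and write $x=(2t\eta,t^2-|\eta|^2)$, with $t>0$ and $\eta\in\RR^{n-1}$. Then $\alpha=t^2$, $r=t^2+|\eta|^2$, $dx=2^nr\,t^{n-2}dt\,d\eta$, and
\[
4r(\Delta-\kappa^2)=\partial_t^2+\frac{n-2}t\partial_t-4\kappa^2t^2-\frac\Lambda{t^2}-\mathcal H.
\]
Here $\Lambda\ge0$ is the spherical Laplacian in $\eta$, and $\mathcal H=-\Delta_\eta+4\kappa^2|\eta|^2$. In this proof a prime means $\partial_t$ and a dot means $\alpha\partial_\alpha$. Define $\Psi$ by
\[
e^{2\Psi}=\alpha^{7/2}(1+\alpha/\ell)\exp\Big(2\kappa\alpha+2\int_0^\alpha p\Big).
\]
Then
\[
\Psi'=\frac{2(\kappa\alpha+S)}t,\qquad S=\frac74+\frac\alpha{2(\ell+\alpha)}+\alpha p(\alpha).
\]
We have $S\ge T(\alpha)$, $|\ddot S|\le\dot S$ and $\dot S\ge\alpha pd\ge\alpha p^2/\lambda$. If $\alpha,\ell\ge\alpha_0$ with $\alpha_0$ large, then $S\le2\alpha p$, and so $S^2\le\kappa\alpha\dot S$.

Let $y\in C_c^\infty(\{\alpha>\alpha_0\})$ and $U=t^{n/2-1}e^\Psi y$. Then
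\[
U''-2\Psi'U'+(B-t^{-2}\Lambda-\mathcal H)U=4r\,t^{n/2-1}e^\Psi(\Delta-\kappa^2)y=:\tilde g,
\]
where, with $c_n=(n-2)(n-4)/4\ge-1/4$,
\[
B=8\kappa S-2\kappa+\frac{4S^2+2S-4\dot S-c_n}\alpha,\qquad\dot B\ge8\kappa\dot S-\frac{7S^2}\alpha\ge\frac{S^2}\alpha.
\]
Pair the equation with $-2U'$ in $L^2(dt\,d\eta)$. The term with $\mathcal H$ drops out and the term with $\Lambda$ is nonnegative, so
\[
\int4\Psi'|U'|^2+B'|U|^2\le2\int|\tilde g||U'|.
\]
Since $\Psi'\ge2\kappa t$ and $B'=2\dot B/t$, we get $\int S^2\alpha^{-1}|U|^2/t\le C\int|\tilde g|^2/t$. As $e^{2\Psi}/t\sim\alpha M(\alpha)e^{2\kappa\alpha}$, this implies
\[
\int T(\alpha)^2M(\alpha)e^{2\kappa\alpha}|y|^2\,\frac{dx}r\le C\int r\alpha M(\alpha)e^{2\kappa\alpha}|(\Delta-\kappa^2)y|^2dx,
\]
with $C$ independent of $\alpha_0$.

By \eqref{eq.psi} and ellipticity, the derivatives of $\psi$ up to order two also decay rapidly after multiplication by $e^{\kappa\alpha}$. Since $M$ grows polynomially, we may take $y=\chi(\alpha)\psi$, where $\chi$ is smooth, vanishes for $\alpha\le\alpha_0+1$ and equals $1$ for $\alpha\ge\alpha_0+2$. By \eqref{eq.psi}, the region $\alpha\le\alpha_0+2$ contributes a bounded amount to all the integrals. The term $q_1\psi$ is absorbed for large $\alpha_0$, because $r\alpha|q_1|^2\le C/(\alpha_0r)$ on the support of $\chi$. Finally $r\alpha M(\alpha)e^{2\kappa\alpha}|\psi_2|^2\le CM(r)$.
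\end{proof}

\begin{lemma}\label{lem.exp}
The function $e^{\kappa r}\psi$ decays rapidly.
\end{lemma}

\begin{proof}
For $e=\theta$ we have $|e^{\kappa\alpha}\psi|^2=|Y|\,|e^{\kappa r}\psi|\le C|Y|$. So Lemma \ref{lem.parabolic} applies, by Lemma \ref{lem.rapid}. Now $z=\alpha-(r-\alpha)$, and $p\le\kappa/4$ implies
\[
T(r)^2M(r)\le Ce^{2\kappa(r-\alpha)}T(\alpha)^2M(\alpha).
\]
Therefore
\[
\int\frac{T^2M}{1+r}|Y|^2\le C+C\int\beta\mu^2|f|^2.
\]
Next, $Y$ solves $(-\Delta+2\kappa\partial_z+q_1)Y=fe^{\kappa z}\psi_2$. Test this equation with $\zeta\overline Y$, where $\zeta=TM$. Since $|\nabla\zeta|\le C\zeta T/(1+r)$, $T\le C(1+r)$ and $|e^{\kappa z}\psi_2|\le C/(1+r)$, we obtain
\[
\int TM|\nabla Y|^2\le C\int\frac{T^2M}{1+r}|Y|^2+C\int M|f|^2\le C+C\int\beta\mu^2|f|^2.
\]
The same holds for every $\kappa$ and both signs. Thus \eqref{eq.closed} becomes
\[
\int T^{1/4}\mu^2\mathcal E\le C_1+C_1\int\mu^2\mathcal E.
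\]
There is an $R$ such that $T^{1/4}\ge2C_1$ when $r,\ell\ge R$, and $\mu$ is bounded on $r\le R$ uniformly in $\ell$. Hence $\int\mu^2\mathcal E$ stays bounded as $\ell\to\infty$. Passing to the limit in Lemma \ref{lem.parabolic}, we conclude that for any $e\in\SP^{n-1}$,
\begin{equation}\label{eq.implication}
e^{\kappa\alpha_e}\psi\text{ decays rapidly}\quad\Longrightarrow\quad e^{(\kappa+\lambda)\alpha_e}\psi\in L^2_{-1/2}.
\end{equation}

Suppose that $e$ satisfies the hypothesis of \eqref{eq.implication} and that $|e'-e|\le\lambda/(4\kappa)$. Where $\alpha_e\ge r/2$ we have $\kappa\alpha_{e'}\le(\kappa+\lambda)\alpha_e-3\lambda r/8$. Where $\alpha_e\le r/2$ we have $\alpha_{e'}\le3r/4$, and we can use \eqref{eq.psi}. So $e'$ satisfies the hypothesis too. Since it holds for $\theta$ and the sphere is connected, it holds for every $e$. Finitely many of the cones $(\kappa+\lambda)\alpha_e>(\kappa+\lambda/2)r$ cover $\RR^n\setminus\{0\}$, and the lemma follows from \eqref{eq.implication}.
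\end{proof}

For eigenfunctions of a single operator, the dependence of the decay rate on the direction is studied in \cite{HS}. With Lemma \ref{lem.exp} we can use radial weights for $\psi$.

\begin{lemma}\label{lem.radial}
For the family (I) and large $\tau$,
\[
\tau^{1/2}\int\mu^2|\partial_zY|^2\le C\int\beta\mu^2|f|^2.
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem.carleman} to $\psi$, with $k^2=-\kappa^2$ and with $T$ replaced by
\[
T_1+\kappa r\sim\tau+r,\qquad T_1=T+\frac r{2(1+r)}+\frac r{2(\tau+r)}.
\]
This is allowed by Lemma \ref{lem.exp}, \eqref{eq.psi} and ellipticity. By \eqref{eq.mu}, the square of the new weight is comparable to $(1+r)\zeta$, where $\zeta=e^{2\kappa r}\mu^2$. The terms $\kappa^2r^2$ cancel in $Q$, and separating the cases $r\le\tau$ and $r\ge\tau$ we find
\[
Q\ge\tfrac12T_1(\dot T_1+\kappa r)\ge c\,\tau^{1/2}\beta\,(\tau+r).
\]
Hence, using also \eqref{eq.cacc} with $b=C(1+\tau/r)$,
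\[
\tau^{1/2}\int\zeta\big((1+\tau/r)^2|\psi|^2+|\nabla\psi|^2\big)\le C\int r(1+r)\zeta\,|q_1\psi-f\psi_2|^2.
\]
By \eqref{eq.psi} the right side is at most $C\int\zeta|\psi|^2+C\int\beta\mu^2|f|^2$, and the first term is absorbed. It remains to note that $|\partial_zY|\le e^{\kappa r}(\kappa|\psi|+|\nabla\psi|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo.2}]
For the family (I) we have $\tau\le T\le2\tau$. By \eqref{eq.closed} and Lemma \ref{lem.radial},
\[
\tau^{1/4}\int\mu^2\mathcal E\le C\int\mu^2\mathcal E<\infty.
\]
Taking $\tau$ large gives $\mathcal E=0$, and so $q_1=q_2$.
\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we prove Propositions \ref{prop.size} and \ref{prop.formula}. The statements about $v^-$ follow from those about $v=v^+$ by changing $(s,\theta)$ to $(-s,-\theta)$.

For $\sigma>1$ and $n\ge3$, the norm of $R_0(k):L^2_\sigma\to L^2_{-\sigma}$ is at most $C\jp k^{-1}$ in $\Im k\ge0$; see \cite{Ag} for large $k$ and \cite{KY} for small $k$. Let $G(k)=e^{-ikz}R_0(k)e^{ikz}$. For $\Im k\ge0$ its convolution kernel is bounded by
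\[
C\big(|x|^{2-n}+|k|^{(n-3)/2}|x|^{(1-n)/2}\big).
\]
The Phragm\'en-Lindel\"of principle, applied to the matrix elements of $(k+i)G(k)$ between test functions, then gives
\begin{equation}\label{eq.G}
\norm{G(k)}_{L^2_\sigma\to L^2_{-\sigma}}\le C\jp k^{-1},\qquad\Im k\ge0,\quad\sigma>1.
\end{equation}
Using this with a smaller $\sigma$, we see that $G(k)$ is a uniform limit of its truncations to balls. So it is compact, continuous in $\Im k\ge0$ and holomorphic in the interior. For real $k\ne0$,
\begin{equation}\label{eq.LS}
\widehat v(k)=(1+G(k)q)^{-1}\widehat v_0(k),\qquad\text{where }\widehat v_0(k)=-G(k)(q).
\end{equation}

If $n\ge4$, \eqref{eq.G} shows that $\widehat v_0$ is in the Hardy space of the upper half plane with values in $L^2_{-\sigma_0}$. The same is true if $n=3$, as we now check. The kernel of $G(k)$ is $e^{ik(|x|-z)}/(4\pi|x|)$. Use the parabolic coordinates
\[
x-y=\big(\sqrt{st}\cos\varphi,\sqrt{st}\sin\varphi,(t-s)/2\big),\qquad s,t>0,
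\]
in which $|x-y|=(s+t)/2$ and $dy=\frac12|x-y|\,ds\,dt\,d\varphi$. We find that $v_0=0$ for $s<0$, and
\[
v_0(s,x)=-\frac1{8\pi}\int_0^{2\pi}\!\!\int_0^\infty q(y)\,dt\,d\varphi\qquad\text{for }s>0.
\]
Write $\rho=2+2a$. By the Cauchy-Schwarz inequality $|v_0|^2\le CI(s)J(s)$, where
\[
I(s)=\iint\jp y^{-1-a}dt\,d\varphi,\qquad J(s)=\iint\jp y^{-3-3a}dt\,d\varphi.
\]
Since $\partial y_3/\partial t=-1/2$, we have $I\le C$. Also
\[
\int_0^\infty J\,ds=2\int\frac{\jp y^{-3-3a}}{|x-y|}\,dy\le\frac C{\jp x}.
\]
Thus $[v_0]\le C\jp x^{-1/2}$, which proves the claim.

\begin{proof}[Proof of Proposition \ref{prop.size}]
An element of the kernel of $1+R_0(0)q$ in $L^2_{-\sigma_0}$ is a bounded solution of $H\psi=0$ tending to zero. This follows from the Cauchy-Schwarz inequality if $n=3$, and from elliptic regularity if $n\ge4$. So, as $q$ is regular, $(1+G(k)q)^{-1}$ is bounded on $L^2_{-\sigma_0}$ uniformly in $k\in\RR$. In particular $v\in X_{-\sigma_0}$.

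Let $n=3$. Since $\widehat v-\widehat v_0=-G(k)(q\widehat v)$, the inequalities of Minkowski and Cauchy-Schwarz give
\[
[v-v_0](x)\le\int\frac{|q(y)|\,[v](y)}{4\pi|x-y|}\,dy\le C\jp x^{1/2+\sigma_0-\rho},
\]
and the exponent is less than $-1/2$. We put $v^\flat=1_{s\le1}v_0$, and we may assume that $r$ is large.

Let $s\ge1$. The points with $|y|\ge r^{1/8}$ contribute at most $Cr^{-a/8}$ to $I(s)$. If $|y|\le r^{1/8}$, then $t$ lies in an interval of length $4r^{1/8}$ and $s+t\ge r$. If moreover $t\ge r^{-1/4}$, then $\sqrt{st}\ge cr^{3/8}$, and so $\varphi$ lies in a set of measure at most $Cr^{-1/4}$. The set of $(t,\varphi)$ with $|y|\le r^{1/8}$ therefore has measure at most $Cr^{-1/8}$. Hence $I(s)\le Cr^{-a/8}$, and
\[
[v_0-v^\flat]\le Cr^{-1/2-a/16}.
\]
This proves the bound for $v^\sharp=v-v^\flat$. For the low frequencies, we split the integral defining $v_0$ at $|y|=r^{1/2}$ and get
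\[
\sup_k|\widehat{v^\flat}(k,x)|\le\frac Cr\int_{|y|\le r^{1/2}}\jp y^{-\rho}dy+C\int_\RR(r^{1/2}+|y_3|)^{-\rho}dy_3\le Cr^{-1/2-a}.
\]

Let now $n\ge4$. Since $G(k)$ commutes with derivatives,
\[
(1+G(k)q)\partial^\gamma\widehat v=-G(k)\big(\partial^\gamma q+\partial^\gamma(q\widehat v)-q\partial^\gamma\widehat v\big).
\]
By induction, every derivative of $\widehat v$ is bounded in $L^2_{-\sigma_0}$ uniformly in $k$. So the functions $g_k=q(1+\widehat v(k))$ form a bounded set in the Schwartz class. The explicit formula for the Schr\"odinger group then gives $|e^{it\Delta}g_k(x)|\le C(1+t+|x|)^{-2}$ for $t\geq0$. For $k>0$,
\[
|\widehat v(k,x)|=\Big|\int_0^\infty(e^{it\Delta}g_k)(x-2kt\theta)\,dt\Big|\le\frac C{1+k+r}.
\]
For the last step, note that $1+t+|x-2kt\theta|$ is at least $c(1+t+r)$ if $k\le1$, and at least $c(1+r/k+|z-2kt|)$ if $k\ge1$. Negative $k$ follow by conjugation. Integration in $k$ gives the statement with $\delta=1/2$.
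\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.formula}]
Write $q=q_c+q_\infty$, where $q_c$ has compact support and both $G(k)q_\infty$ and $R_0(k)q_\infty$ have norm at most $1/2$ on $L^2_{-\sigma_0}$ for $\Im k\ge0$. Let $\Im k>0$, suppose that $(1+Gq)y=y_0$, and put $y_1=(1+Gq_\infty)^{-1}y_0$. Then $y-y_1=-(1+Gq_\infty)^{-1}G(q_cy)$. Conjugating the Neumann series term by term, we get
\[
\phi:=e^{ikz}(y-y_1)=-(1+R_0q_\infty)^{-1}R_0(e^{ikz}q_cy).
\]
So $\phi\in H^2$ and $(H-k^2)\phi=-e^{ikz}q_cy_1$. By the Fredholm alternative $1+G(k)q$ is invertible unless $k$ is one of the points $i\kappa$, and
\begin{equation}\label{eq.poles}
y=y_1-e^{-ikz}(H-k^2)^{-1}(e^{ikz}q_cy_1).
\end{equation}

Thus \eqref{eq.LS} extends $\widehat v$ to the upper half plane. Outside any neighborhood of $0$ and of the points $i\kappa$, the operator $(1+Gq)^{-1}$ is bounded and continuous up to the real axis. Restrict $x$ to a ball. By \eqref{eq.poles}, $\widehat v$ has at most simple poles at the points $i\kappa$. The principal parts are $e^{\kappa z}\psi_\kappa^+/(\kappa+ik)$, with $\psi^+_\kappa\in\ker(H+\kappa^2)$ independent of the ball.

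After subtracting them we obtain a holomorphic function bounded by $C(1+(\Im k)^{-3})$, because $\norm{(H-k^2)^{-1}}\le C(\Im k)^{-2}$ near $0$. It is therefore the Fourier-Laplace transform of a tempered distribution supported in $s\ge0$. Away from $k=0$, its boundary value agrees with the Fourier transform of
\[
v-1_{s<0}\sum_\kappa e^{\kappa(s+z)}\psi_\kappa^+.
\]
So this function coincides for $s<0$ with a polynomial in $s$. It is square integrable by hypothesis, and hence the polynomial is zero. This proves \eqref{eq.past}.

Finally, $(P+q)v^\pm=-q\,\delta_0(s)$, so $2\partial_zv^\pm+q1_{s>0}$ is continuous in $s$ with values in $H^{-2}_{loc}$. Hence
\[
2\partial_z(v^+-v^-)(0)=-q+2\partial_zv^+(0-)-2\partial_zv^-(0+),
\]
and \eqref{eq.formula} follows from \eqref{eq.past}.
\end{proof}

\end{document}
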